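\documentclass[10pt,envcountsame]{llncs}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}

\begin{document}
\title{Tight Approximation Bounds for\\ Unsplittable Flow on a Path with Time Windows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
We study Unsplittable Flow on a Path with Time Windows, in which the edges of a path have capacities and each of $n$ jobs has a demand, a length, a weight and a window. One must place a maximum-weight set of jobs, each on a subpath of its length inside its window, without exceeding any capacity. Grandoni et al.\ gave an $O(\log n/\log\log n)$-approximation and Armbruster et al.\ proved APX-hardness, which left open whether a constant ratio is possible. We show that it is not, unless $\mathrm{P}=\mathrm{NP}$. We give a deterministic $O(\sqrt{\log\log n})$-approximation, which also applies when every job has an arbitrary list of placements, and we prove that this ratio is optimal up to a constant factor unless $\mathrm{NP}$ has quasi-polynomial-time algorithms.
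\end{abstract}

\section{Introduction}

A provider of bandwidth or energy has a supply that varies over time, and usually receives more requests than it can serve. Many customers do not mind exactly when they are served, as long as the service is uninterrupted and meets a deadline. The provider must then decide both whom to serve and when.

Time is modeled by a path whose edge capacities are the available supply. In \textbf{Unsplittable Flow on a Path} (UFP), a request is a task with a fixed subpath, a demand and a weight, and we look for a heaviest set of tasks that fits. In \textbf{UFP with Time Windows} (TW-UFP), a request is a job that may be placed on any subpath of a given length inside a given window. In the more general \textbf{UFP with Bags} (Bag-UFP), a request is an arbitrary set of tasks, called a bag, from which at most one may be chosen.

UFP itself is well understood. Bonsma et al.~\cite{BSW} obtained the first constant ratio, by representing the tasks of large demand as rectangles, and Grandoni, M\"omke and Wiese~\cite{GMW} found a polynomial-time approximation scheme. With bags, Spieksma~\cite{Spieksma} proved APX-hardness already for unit demands and capacities, and Bar-Noy et al.~\cite{BarNoy} obtained a constant ratio for uniform capacities.

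For general capacities, Chakaravarthy et al.~\cite{CCGRS} gave an $O(\log n)$-approximation for Bag-UFP. Grandoni, Ingala and Uniyal~\cite{GIU} improved the ratio to $O(\log n/\log\log n)$, and to a constant when all weights are equal. These ratios are still listed as the state of the art, even for TW-UFP, in~\cite{AGTW}. For independent sets of rectangles without bags, Chalermsook and Walczak~\cite{CW} obtained the ratio $O(\log\log n)$.

Armbruster et al.~\cite{AGHTW} proved that TW-UFP is APX-hard, and gave a quasi-polynomial-time $(2+\varepsilon)$-approximation that slightly exceeds the capacities. As far as we know, no stronger lower bound was available for either problem, and the existence of a constant-factor approximation was open for both.

\subsection{Our Results}

We determine the approximability of TW-UFP and Bag-UFP up to a constant factor. We give a deterministic $O(\sqrt{\log\log n})$-approximation for Bag-UFP with $n$ bags. We also prove that TW-UFP has no constant-factor approximation unless $\mathrm{P}=\mathrm{NP}$, and no $o(\sqrt{\log\log n})$-approximation unless $\mathrm{NP}$ has quasi-polynomial-time algorithms. The lower bounds hold even if every window is the whole path.

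The algorithm takes the language of stars from the approach of Fernandes and Schouery~\cite{FS} to the Max-Buying Problem. They write a solution as a collection of \emph{stars}, each formed by a center and its set of leaves, solve a linear program over stars, and let every center draw its star independently. For a variant with ordered prices they also gather consecutive geometric classes into bands. Our independent draws and our bands resemble theirs. Here the centers are not part of the input: we derive them from a fractional solution, with one family of centers for each band of scales. The square root comes from balancing the number of bands against their width.

Our stars resemble group Steiner trees. We therefore relax them compactly instead of generating columns, and draw them with the procedure of Garg, Konjevod and Ravi~\cite{GKR}. We also borrow the rectangles of~\cite{BSW}, the separate treatment of corner intersections from~\cite{CH}, the covering by few cliques used for equal weights in~\cite{AGLW,GIU}, and the round-or-cut method of Carr et al.~\cite{CFLP}.

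In the lower bound, Lemma~\ref{lem:cost} is a variant, with a direct proof, of the recursive group Steiner constructions of Halperin et al.~\cite{HKKSW} and of Halperin and Krauthgamer~\cite{HK}. The new step staggers and nests many copies of it so that they compete for capacity. To pin jobs to prescribed places we trade length against demand, in the spirit of~\cite{AGHTW}.

Section~\ref{sec:model} fixes the notation. Section~\ref{sec:alg} contains the algorithm, Sect.~\ref{sec:hard} the lower bound, and Sect.~\ref{sec:final} some closing comments. Two standard proofs are given in Appendix~\ref{app:omitted}, and the randomness is removed in Appendix~\ref{app:derand}.

\section{Model and Notation}\label{sec:model}

The path is given edge by edge, from left to right, and edge $e$ has capacity $c_e>0$. An \emph{interval} is a set of consecutive edges, and its \emph{ends} are its first and last edges.

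\begin{definition}
In \emph{Bag-UFP} we are given tasks partitioned into $n$ bags. Task $u$ has an interval $P_u$, a demand $d_u>0$ and a weight $w_u>0$. A set of tasks is \emph{feasible} if it has at most one task from each bag and, for every edge $e$, its tasks with $e\in P_u$ have total demand at most $c_e$. We seek a feasible set of maximum weight.
\end{definition}

\begin{definition}
\emph{TW-UFP} is the special case in which every bag is a \emph{job}: its tasks share one demand and one weight, and their intervals are all the intervals of a given length inside a given window.
\end{definition}

We say that $e$ is \emph{lower} than $f$ if $c_e<c_f$, or if $c_e=c_f$ and $e$ is to the left of $f$.

\begin{definition}
The \emph{anchor} $e_u$ of a task $u$ is the lowest edge of $P_u$, and $b_u$ is its capacity. We assume that $d_u\le b_u$. Among the intervals containing $e_u$, let $D_u$ be the maximal one whose lowest edge is $e_u$, and let $W_u$ be the maximal one whose capacities all exceed $b_u-d_u$.
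\end{definition}

Thus $P_u\subseteq D_u\subseteq W_u$, an edge adjacent to $D_u$ is lower than $e_u$, and any two intervals $D_u$ and $D_a$ are nested or disjoint.

A task is \emph{small} if $d_u\le b_u/8$, and \emph{large} otherwise. A constant ratio for small tasks is known~\cite{CCGRS,GIU}; Appendix~\ref{app:omitted} proves the following version.

\begin{lemma}\label{lem:small}
Bag-UFP with only small tasks has a $128$-approximation.
\end{lemma}

\begin{definition}
The \emph{rectangle} of a large task $u$ is $P_u\times(b_u-d_u,b_u]$. Its \emph{top points} are the points $(e,b_u)$ where $e$ is $e_u$ or an end of $P_u$. A \emph{clique} is either the set of large tasks of a bag or, for two edges $e$ and $f$, the set of large tasks whose rectangles contain $(e,c_f)$. A \emph{packing} is a set of large tasks that has at most one task in each clique.
\end{definition}

Equivalently, the tasks of a packing have distinct bags and disjoint rectangles. A packing is feasible, since over an edge $e$ its rectangles occupy disjoint parts of $(0,c_e]$. We need the following converse.

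\begin{lemma}[Bonsma et al.~\cite{BSW}]\label{lem:bsw}
Let $k\ge2$ be an integer. A set of tasks that respects the capacities and has $d_u>b_u/k$ for all its tasks can be partitioned into $2k$ sets with pairwise disjoint rectangles.
\end{lemma}

For a vector $x$ indexed by tasks and a set $Z$, we write $x(Z)=\sum_{u\in Z}x_u$ and $w\cdot x=\sum_uw_ux_u$.

\section{An Algorithm for Bags}\label{sec:alg}

By Lemmas~\ref{lem:small} and~\ref{lem:bsw}, it suffices to approximate a heaviest packing, so in this section all tasks are large. Scale the weights so that the largest is $1/2$, delete the tasks lighter than $1/(4n)$, and round the other weights down to powers of two. A packing has at most $n$ tasks, so the optimum drops by a factor of at most four. Now $w_u=2^{-\ell(u)}$, where the \emph{level} $\ell(u)$ lies between $1$ and $L=\lceil\log_2 4n\rceil$.

Fix a vector $\bar x\ge0$ with $\bar x(Q)\le1$ for every clique $Q$. We will build a star formulation from $\bar x$, and then either round $\bar x$ or separate it from all packings.

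The \emph{special edges} of a task $u$ are $e_u$ and the ends of $P_u$ and $W_u$. We define sets of \emph{markers} $\emptyset=M_0\subseteq M_1\subseteq\dots\subseteq M_L$. For $\ell\ge1$, give each edge a load equal to the sum of $\bar x_u$ over the tasks of level at most $\ell$ for which it is special. Scan the path from left to right, adding up the loads. Whenever the sum exceeds $240$, mark the current edge and reset the sum to zero. The set $M_\ell$ consists of these edges and those of $M_{\ell-1}$.

\begin{definition}
A \emph{block} of level $\ell$ is a maximal interval disjoint from $M_\ell$. Blocks of different levels are regarded as distinct, so the blocks form a tree whose root, of level $0$, is the whole path. For a block $B$ of level $\ell$, let $N(B)$ be the set of tasks of level at most $\ell$ with a special edge in $B$.
\end{definition}

The scan for level $j$ marks at most $5X_j/240$ edges, where $X_j$ is the sum of $\bar x_u$ over $\ell(u)\le j$. Since $\sum_j2^{-j}X_j\le2\,w\cdot\bar x$, we have
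\begin{equation}\label{eq:markers}
\bar x(N(B))\le240\ \text{ for every block }B,\qquad
\sum_{\ell=1}^L2^{-\ell}|M_\ell|\le\frac{w\cdot\bar x}{12}.
\end{equation}

\begin{definition}
We define three \emph{classes} of tasks, and give each of their tasks $u$ an \emph{arm} $A_u$ and a \emph{reach} $R_u$. Write $M=M_{\ell(u)}$.
\begin{itemize}
\item Task $u$ is \emph{inner} if $P_u\cap M=\emptyset$. Then $A_u=P_u$ and $R_u=W_u$.
\item Task $u$ is \emph{rising} if $P_u\cap M\ne\emptyset$, $W_u\cap M=D_u\cap M$, and all these markers are strictly to the right of $e_u$. Then $A_u$ is the interval from the left end of $W_u$ to $e_u$, and $R_u=P_u$.
\item \emph{Falling} tasks are defined like rising ones, with left and right exchanged.
\end{itemize}
\end{definition}

In every case $A_u$ contains $e_u$, avoids $M_{\ell(u)}$, and has special edges of $u$ as its ends. For $r\le\ell(u)$ let $B_r(u)$ be the block of level $r$ that contains $A_u$, and let $B(u)=B_{\ell(u)}(u)$.

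\begin{lemma}\label{lem:class}
Some class $U$ satisfies $\sum_{u\in U}w_u\bar x_u\ge w\cdot\bar x/6$.
\end{lemma}
\begin{proof}
Fix a level $\ell$ and let $M=M_\ell$. We cover the tasks of level $\ell$ that belong to no class by $6|M|$ cliques. By~\eqref{eq:markers}, the tasks in no class then contribute at most half of $w\cdot\bar x$, which proves the lemma. Every such task has $P_u\cap M\ne\emptyset$.

Suppose first that $e_u\in M$ or that $D_u$ has markers on both sides of $e_u$. Then $e_u$ is a marker or the lowest edge between two consecutive markers. There are at most $2|M|$ such edges $e$, and all rectangles anchored at $e$ contain $(e,c_e)$.

Otherwise, $X=D_u\cap M$ lies on one side of $e_u$, and $W_u$ contains a marker outside $X$. The possible sets $X$ form a laminar family of nonempty subsets of $M$, so there are at most $2|M|$ of them. It remains to show that the tasks with a given $X$ and a given side lie in one clique. Their intervals $P_u$ all contain the marker $e$ of $X$ nearest to their anchors. Their intervals $D_u$ are nested; let $D_a$ be the largest. Each $W_u$ meets $D_a$ and contains a marker outside $D_a$, so it contains an edge $f$ adjacent to $D_a$. Hence $b_u-d_u<c_f\le b_a\le b_u$, and all these rectangles contain $(e,b_a)$. \qed
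\end{proof}

Fix such a class $U$. For distinct $a,u\in U$, we say that $a$ \emph{obstructs} $u$ if $e_u\in A_a$ and $e_a\in R_u$.

\begin{lemma}\label{lem:obstruct}
The tasks of $U$ have the following properties.
\begin{itemize}
\item[(a)] If $a$ obstructs $u$, then their rectangles intersect.
\item[(b)] If the rectangles of two tasks intersect, then one rectangle contains a top point of the other, or one task obstructs the other.
\item[(c)] If $a$ obstructs $u$, and $p$ satisfies $e_u\in A_p$ and $e_p\notin R_u$, then $e_p\notin A_a$.
\end{itemize}
\end{lemma}
\begin{proof}
The arguments for rising and falling tasks are symmetric, so we omit the falling case.

(a) Inner tasks share the point $(e_u,b_a)$, and rising tasks share $(e_a,b_u)$.

(b) Name the tasks so that $e_u$ is lower than or equal to $e_a$. Then $b_a-d_a<b_u\le b_a$. If $e_a=e_u$, the rectangle of $a$ contains a top point of $u$. The same holds if $e_a\notin P_u$, since $P_a$ then contains an end of $P_u$. In the remaining case, $e_a\in P_u$, $e_u\notin D_a$ and $D_a\subseteq D_u\subseteq W_a$.

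If the tasks are inner, this says that $u$ obstructs $a$. If they are rising and $e_u$ is to the left of $e_a$, it says that $a$ obstructs $u$. Finally, suppose that they are rising and $e_u$ is to the right of $e_a$, and hence of $D_a$. The interval $D_a$ contains a marker of $M_{\ell(a)}$. This marker lies in $D_u$ to the left of $e_u$, so it is not in $M_{\ell(u)}$, and therefore $\ell(u)<\ell(a)$. But $D_u$ has a marker of $M_{\ell(u)}\subseteq M_{\ell(a)}$ to the right of $e_u$. It lies in $W_a\setminus D_a$, which is impossible because $a$ is rising.

(c) For inner tasks we have $b_p\le b_u-d_u$, as otherwise $P_p\subseteq W_u$. Also $b_a>b_u-d_u$, so $e_p\notin P_a$. For rising tasks neither $e_a$ nor $e_p$ is to the left of $e_u$, and only $e_a$ is in $P_u$. So $e_p$ is to the right of $e_a$, the right end of $A_a$. \qed
\end{proof}

We can now introduce the stars. Let $t=\lceil\sqrt{\log_2(L+1)}\,\rceil$ and $K=2^t$. Then $K^t>L$ and $t=O(\sqrt{\log\log n})$.

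\begin{definition}
A level $r$, with $0\le r\le\ell(u)$, is \emph{safe} for $u\in U$ if every task of level at most $r$ that obstructs $u$ belongs to $N(B_r(u))$.
\end{definition}

\begin{definition}
A \emph{proper center} is a pair $i=(\beta,B^i)$, where $0\le\beta<t$ is an integer and $B^i$ is a block whose level $r$ is a multiple of $K^\beta$. Its tree $T_i$ consists of $B^i$ and its descendants of level less than $r+K^\beta+K^{\beta+1}$. A block of $T_i$ is \emph{young} if its level is less than $r+2K^\beta$, and \emph{old} otherwise. The \emph{leaves} of $i$ are the tasks $u\in U$ with $B(u)\in T_i$ for which $r$ is safe.

In addition, each $u\in U$ for which $\ell(u)$ is safe has a \emph{trivial center} $i$, with $B^i=B(u)$, no tree, and $u$ as its only leaf. A \emph{star} is a center together with some of its leaves.
\end{definition}

Let $\mathcal Q$ consist of the cliques and, for every edge $e$, the set $Q_e=\{a\in U:e\in A_a\}$. Task $u$ is \emph{under} a block $B$ if $B(u)$ is $B$ or a descendant of $B$. The formulation has nonnegative variables $x_u$ for all tasks, $z_{i,u}$ for each leaf $u$ of a center $i$, and $y_{i,B}$ for each $B\in T_i$. The variable $z_{i,u}$ says that $u$ is in the star of $i$. For an old block $B$, the variable $y_{i,B}$ says that this star has a task under $B$. The constraints are
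\begin{align}
\textstyle\sum_i z_{i,u}&=x_u &&\text{for } u\in U,\tag{S1}\\
y_{i,B}&=1 &&\text{for young } B\in T_i,\tag{S2}\\
y_{i,B}&\le y_{i,B'} &&\text{for } B\text{ a child of }B'\text{ in }T_i,\tag{S3}\\
\textstyle\sum_{u\in Q\text{ under }B}z_{i,u}&\le2y_{i,B} &&\text{for } Q\in\mathcal Q\text{ and } B\in T_i,\tag{S4}\\
\textstyle\sum_{i:\,B\text{ old in }T_i}y_{i,B}&\le1+x(N(B)) &&\text{for every block } B.\tag{S5}
\end{align}
We call this system $\mathrm{S}(\bar x)$. It has polynomial size, and it depends on $\bar x$ only through the markers and the class.

\begin{lemma}\label{lem:valid}
The incidence vector $x$ of any packing extends to a solution of $\mathrm{S}(\bar x)$.
\end{lemma}
\begin{proof}
Let $S$ be the intersection of the packing with $U$. For $u\in S$ put
\[
r(u)=\min\bigl\{\ell(u),\ \max\{\ell(p):p\in S\setminus\{u\},\ e_u\in A_p\}\bigr\},
\]
where an empty maximum is $0$. We claim that every level $r\le r(u)$ is safe for $u$. This is vacuous for $r=0$. Otherwise there is a task $p\in S\setminus\{u\}$ with $e_u\in A_p$ and $\ell(p)\ge r$, so $A_p\subseteq B_r(u)$. By Lemma~\ref{lem:obstruct}(a), $e_p\notin R_u$. If $a$ obstructs $u$, then by Lemma~\ref{lem:obstruct}(c) the arm $A_a$ contains $e_u$ but not $e_p$. It therefore has an end in $A_p$, which proves the claim.

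If $r(u)=\ell(u)$, assign $u$ to its trivial center. Otherwise define $\beta$ by
\[
K^\beta\le\ell(u)-r(u)<K^{\beta+1},
\]
round $r(u)$ down to a multiple $r$ of $K^\beta$, and assign $u$ to the center $(\beta,B_r(u))$, of which it is a leaf. Let $z$ record this assignment. Put $y_{i,B}=1$ if $B$ is young or some task assigned to $i$ is under $B$, and $y_{i,B}=0$ otherwise. Then (S1)--(S3) hold, and so does (S4) for cliques.

Let $u$ and $a$ be distinct tasks assigned to the same proper center, with parameters $\beta$ and $r$. Then $\ell(a)\ge r+K^\beta>r(u)$ and $\ell(u)>r(u)$, so $e_u\notin A_a$. Among any three arms through an edge $e$, two have their anchors weakly on the same side of $e$, and one of these contains the anchor of the other. Hence a star has at most two tasks in $Q_e$, which gives (S4).

For (S5), let $B$ have level $\ell$. Consider a task $u$ under $B$ such that $B$ is old in the tree of the center of $u$. Then
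\[
r(u)+K^\beta<\ell\le\ell(u)<r(u)+K^{\beta+1}.
\]
So $B$ and the number $r(u)$ determine $\beta$, and hence the center. Moreover, $r(u)$ is the largest level, less than $\ell$, of a task $p\in S$ with $e_u\in A_p$, or $0$ if there is none. The tasks with $A_p\supseteq B$ contribute the same value to this maximum for every $u$. Any other such $p$ has an end of $A_p$ in $B$, so it is in $N(B)$. Thus $r(u)$ takes at most $1+|S\cap N(B)|$ values. \qed
\end{proof}

Suppose now that $\bar x$ itself extends to a solution $(\bar x,y,z)$ of $\mathrm{S}(\bar x)$. Put
\[
\rho=\frac1{1000},\qquad\theta=\frac{\rho}{100\,t},\qquad
q_{i,B}=\rho\min\Bigl\{\frac1t,\ y_{i,B}+\frac1{tK}\Bigr\}.
\]
The numbers $q_{i,B}$ start at $\rho/t$ at the root of $T_i$, never increase down the tree, and stay at least $\rho/(tK)$. The following procedure draws a star for every center and then resolves the conflicts. All its coins are independent.

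\medskip
\noindent\textsc{RoundStars}$(\bar x,y,z)$
\begin{enumerate}
\item For each proper center $i$, declare $B^i$ \emph{alive for $i$} with probability $q_{i,B^i}$. If $B'$ is alive for $i$, declare each child $B$ of $B'$ in $T_i$ alive for $i$ with probability $q_{i,B}/q_{i,B'}$.
\item For each leaf $u$ of a proper center $i$ such that $B(u)$ is alive for $i$, \emph{pick} the pair $(i,u)$ with probability $\theta z_{i,u}/q_{i,B(u)}$. If $i$ is trivial, pick $(i,u)$ with probability $\theta z_{i,u}$.
\item Simultaneously discard every picked pair $(i,u)$ for which
\begin{itemize}
\item[(D1)] the task of another picked pair is in the bag of $u$, or its rectangle contains a top point of $u$; or
\item[(D2)] another picked pair $(i,a)$ has $e_u\in A_a$; or
\item[(D3)] a picked pair $(j,a)$ with $j\ne i$ has $a\in N(B^i)\cup N(B(u))$; or
\item[(D4)] $B(u)$ is alive for a center $j\ne i$.
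\end{itemize}
\item Return the tasks of the remaining pairs.
\end{enumerate}

By (S2)--(S4), the probabilities in step~2 are at most $2\theta t/\rho<1$. Every pair $(i,u)$ is picked with probability exactly $\theta z_{i,u}$.

\begin{lemma}\label{lem:round}
\textsc{RoundStars} returns a packing of expected weight at least $\theta\,w\cdot\bar x/12$.
\end{lemma}
\begin{proof}
By (D1) and Lemma~\ref{lem:obstruct}(b), the output is a packing unless there are remaining pairs $(i,u)$ and $(j,a)$ such that $a$ obstructs $u$. Suppose there are. By (D2), $i\ne j$. Let $r$ be the level of $B^i$, which is safe for $u$.
\begin{itemize}
\item If $\ell(a)\le r$, then $a\in N(B^i)$, and (D3) discards $(i,u)$.
\item If $r<\ell(a)\le\ell(u)$, then $i$ is proper and $B(a)$ lies on the path of $T_i$ from $B^i$ to $B(u)$. So $B(a)$ is alive for $i$, and (D4) discards $(j,a)$.
\item If $\ell(a)>\ell(u)$, then $u\in N(B(a))$, and (D3) discards $(j,a)$.
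\end{itemize}
Each case is a contradiction.

Now condition on $(i,u)$ being picked. Call a pair or center a \emph{witness} if it triggers one of (D1)--(D4) for $(i,u)$. We show that the expected number of witnesses is below $1/2$. Together with (S1) and Lemma~\ref{lem:class}, this proves the bound on the weight.

The other centers are independent of $i$. Rule (D1) involves at most four cliques, so by~\eqref{eq:markers} their pairs provide at most $(4+480)\theta<0.005$ witnesses in expectation for (D1) and (D3).

For each $\beta$, the block $B(u)$ belongs to at most $K+1$ trees, and is young in at most two of them. By (S5) and~\eqref{eq:markers}, the expected number of witnesses for (D4) is at most
\[
\sum_jq_{j,B(u)}\le\rho\Bigl(\frac{2t}{t}+241+\frac{t(K+1)}{tK}\Bigr)\le0.245 .
\]

It remains to count the witnesses $(i,a)$ when $i$ is proper. Their tasks lie in five sets of $\mathcal Q$, namely the four cliques and $Q_{e_u}$. Fix one such set $Q$. Let $B^i=C_0,C_1,\dots,C_k=B(u)$ be the path in $T_i$, and abbreviate $q_s=q_{i,C_s}$ and $y_s=y_{i,C_s}$. Let $Z_s$ be the sum of $z_{i,a}$ over the tasks $a\in Q$ under $C_s$, so that $Z_s\le2y_s$ by (S4). If $a\ne u$ and $C_s$ is the last of these blocks that $a$ is under, then $(i,a)$ is picked with conditional probability $\theta z_{i,a}/q_s$. The expected number of these witnesses is therefore at most $\theta$ times
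\[
\frac{Z_0}{q_0}+\sum_{s=1}^kZ_s\Bigl(\frac1{q_s}-\frac1{q_{s-1}}\Bigr).
\]
The first term is at most $2t/\rho$. A term of the sum vanishes unless $q_s<q_{s-1}$. In that case $q_s<\rho/t$, so $q_s\ge\rho y_s$ and $Z_s\le2q_s/\rho$. Hence the sum is at most
\[
\frac2\rho\sum_{s=1}^k\Bigl(1-\frac{q_s}{q_{s-1}}\Bigr)\le\frac2\rho\ln\frac{q_0}{q_k}\le\frac2\rho\ln K\le\frac{2t}\rho .
\]
The five sets contribute at most $20\theta t/\rho=0.2$, and the total is at most $0.45$. \qed
\end{proof}

\begin{theorem}\label{thm:alg}
Bag-UFP, and hence TW-UFP, has a deterministic polynomial-time $O(\sqrt{\log\log n})$-approximation.
\end{theorem}
\begin{proof}
For each power of two $G$ between $1/2$ and $n$, let $\mathcal P_G$ be the convex hull of the incidence vectors of the packings of weight at least $G$. Given a separation oracle for a $0/1$ polytope, the ellipsoid method finds a point of the polytope, or reports that it is empty, in oracle-polynomial time~\cite[Sect.~6.4]{GLS}. We run it on $\mathcal P_G$ and answer a query $\bar x$ as follows.

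If $\bar x$ violates nonnegativity, a clique constraint, or $w\cdot x\ge G$, return that inequality. Otherwise build $\mathrm{S}(\bar x)$ and test by linear programming whether $\bar x$ extends to a solution. If it does not, Farkas' lemma gives an inequality in $x$ that follows from $\mathrm{S}(\bar x)$ and is violated by $\bar x$. A basic certificate has length polynomial in the instance size, and the inequality is valid for $\mathcal P_G$ by Lemma~\ref{lem:valid}, so we return it. If $\bar x$ does extend, we accept it and stop.

Every point of $\mathcal P_G$ would be accepted, by Lemma~\ref{lem:valid} and convexity. So we obtain an accepted point whenever $\mathcal P_G\ne\emptyset$, and in particular for some $G$ that is at least half the weight of a heaviest packing. Lemma~\ref{lem:round}, derandomized in Appendix~\ref{app:derand}, turns this point into a packing of weight at least $\theta G/12=\Omega(G/t)$. We return the best, in the original weights, of these packings and the solution of Lemma~\ref{lem:small}. By Lemma~\ref{lem:bsw} with $k=8$, the ratio is $O(t)$. \qed
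\end{proof}

\section{A Matching Lower Bound for Time Windows}\label{sec:hard}

In this section a \emph{formula} has a set $V$ of variables and $N$ clauses. Each clause is a set of three variables and is satisfied when exactly one of them is true. Every variable occurs in some clause. The following consequence of the PCP theorem is derived in Appendix~\ref{app:omitted}.

\begin{lemma}\label{lem:pcp}
For some constant $\eta\in(0,1)$, it is NP-hard to distinguish satisfiable formulas from \emph{far} formulas, in which every assignment violates at least $\eta N$ clauses.
\end{lemma}

Let $\mu$ be the distribution of a uniform variable of a uniform clause.

\begin{definition}
The \emph{group} of depth $0$ contains only the empty word. A group of depth $j\ge1$ is formed from a clause and, for each of its variables $v$, a group $g_v$ of depth $j-1$. It contains the $3^j$ words $v\lambda$ with $v$ in the clause and $\lambda\in g_v$. In a \emph{random group}, the clause is uniform and the $g_v$ are independent random groups.
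\end{definition}

A uniform word of a random group of depth $j$ has distribution $\mu^j$.

\begin{definition}
For $\Lambda\subseteq V^j$, the \emph{coverage} $p(\Lambda)$ is the probability that a random group of depth $j$ meets $\Lambda$. The \emph{cost} of $\Lambda$ is
\[
\kappa(\Lambda)=\sum_{s=0}^{j-1}3^s\,\Prob_{\alpha\sim\mu^s}(\alpha\text{ is a prefix of a word of }\Lambda).
\]
For a word $\alpha$, let $\Lambda_\alpha=\{\lambda:\alpha\lambda\in\Lambda\}$.
\end{definition}

Given a satisfying assignment, the words made of true variables have coverage $1$ and cost $j$. For a far formula, coverage is more expensive by a factor of order $j$.

\begin{lemma}\label{lem:cost}
Let $\delta=\eta/111$. If the formula is far, then $\kappa(\Lambda)\ge\delta j^2p(\Lambda)$ for every $\Lambda\subseteq V^j$.
\end{lemma}
\begin{proof}
Write $p=p(\Lambda)$ and $\varphi(p)=p+p^2/6$. We prove $\kappa(\Lambda)\ge\delta j^2\varphi(p)$ by induction on $j$. This is immediate if $\Lambda=\emptyset$ or $j\le1$, so assume otherwise.

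Let $p_v=p(\Lambda_v)$. For a uniform clause, let $X$ be the sum of its three values $p_v$, and let $Y$ be the sum of their three pairwise products. Put $\nu=\E X$. The product of the three values is at most $Y/3$, so inclusion--exclusion gives $p\le\nu-\frac23\E Y$. Since $3\,\E_{v\sim\mu}\,p_v^2=\E[X^2-2Y]$ and $\nu\ge p$, it follows that
\[
3\,\E_{v\sim\mu}\,\varphi(p_v)=\nu+\tfrac16\E[X^2-2Y]\ge\varphi(p)+\tfrac16\E\bigl[(X-\nu)^2+2Y\bigr].
\]

Declare $v$ true if $p_v>\nu/2$. A clause with at least two true variables has $2Y\ge\nu^2/2$. A clause with none has $X^2-2Y\le\nu X/2$, and then
\[
(X-\nu)^2+2Y\ge2X^2-\tfrac52\nu X+\nu^2\ge\tfrac7{32}\nu^2 .
\]
So every violated clause has $(X-\nu)^2+2Y\ge p^2/6$. As the formula is far, $3\,\E_{v\sim\mu}\,\varphi(p_v)\ge\varphi(p)+\eta p^2/36$. By induction,
\[
\kappa(\Lambda)=1+3\,\E_{v\sim\mu}\,\kappa(\Lambda_v)\ge\delta(j-1)^2\varphi(p)+1+\frac{\delta\eta(j-1)^2p^2}{36}.
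\]
By the inequality of arithmetic and geometric means, the last two terms add up to at least
\[
\tfrac13\sqrt{\delta\eta}\,(j-1)p\ge\tfrac72\delta(j-1)p\ge3\delta(j-1)\varphi(p)\ge\delta(2j-1)\varphi(p),
\]
which completes the induction. \qed
\end{proof}

We now make many copies of this covering problem compete with each other. Let $h\ge3$ be a power of three, and put
\[
k=2\log_3h,\qquad H=k+h,\qquad m=3^h,\qquad T=h\,3^H .
\]

\begin{definition}
A \emph{gadget} of rank $r\ge1$ is a sequence of positions, organized as follows. It has \emph{valleys} $1,\dots,2m$, in this order. A valley is empty if $r=1$, and is otherwise a sequence of $T$ gadgets of rank $r-1$. Each valley is preceded by a \emph{gap}, and the last valley is followed by one \emph{closing position}.

The gadget also has \emph{threads} $1,\dots,m$, each owning $H$ positions, its \emph{selectors}, which fill the gaps. The first $k$ selectors of thread $i$ lie, in order, in the gap before valley $i$. For $1\le j\le h$, selector $k+j$ lies in the gap before valley $i+(3^j-1)/2$. The order of different threads within a gap is fixed arbitrarily.
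\end{definition}

Thus, for $0\le j<h$, exactly $3^j$ valleys lie between selectors $k+j$ and $k+j+1$ of a thread.

Fix one gadget of rank $h$. From now on, a gadget means this one or one nested in it. It has $D=2^{O(h^2)}$ positions. We measure \emph{time} by the number of positions already passed, and a thread \emph{starts} just before its first selector. A gadget of rank $r$ has \emph{share} $\sigma_r=(2mT)^{r-h}$, and each of its valleys has share $\sigma_r/(2m)$. The gadgets of any one rank have total share $1$. A family of valleys, none nested in another, has total share at most $1$.

We fill the positions with a random word $\omega$. The selectors receive independent letters from $\mu$. The closing position of a gadget receives a pair $(i,g)$, drawn with fresh randomness. The thread $i$ is uniform. If $\lambda$ is the word on its selectors, then $g$ is a random group of depth $H$, conditioned on a uniform word of $g$ being $\lambda$.

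The prefixes of $\omega$ that have positive probability form a tree. A node that ends at the closing position of a gadget $\gamma$ is a \emph{task}. It is described by $(\gamma,i,\xi,g,\lambda)$, where $(i,g)$ is its last letter, $\lambda\in g$ is the word on the selectors of thread $i$ of $\gamma$, and $\xi$ lists all its other letters. We call it a task \emph{of} that thread. The random lists $\xi$ and $\lambda$ are independent, so the node has probability $\Prob(\xi)\Prob(g)/(m3^H)$.

\begin{definition}
The tasks with the same $(\gamma,i,\xi,g)$ form a \emph{bag}. If $\gamma$ has rank $r$, each of them has weight $\sigma_r\Prob(\xi)\Prob(g)/m$. A task $u$ whose thread starts at time $\pi$ \emph{conflicts} with every task that is a proper prefix of $u$ of length greater than $\pi$. A \emph{selection} is a conflict-free set with at most one task from each bag.
\end{definition}

Given a selection, say that $\omega$ \emph{collects} a gadget if its prefix ending at the closing position of that gadget is selected. If $\omega$ is paid $\sigma_r3^H$ for each collected gadget of rank $r$, then the weight of the selection equals the expected payment.

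\begin{lemma}\label{lem:embed}
For $N\ge2$, one can construct in time $N^{2^{O(h^2)}}$ an instance of TW-UFP, with every window equal to the whole path, whose optimum is the maximum weight of a selection.
\end{lemma}
\begin{proof}
There are at most $N^{3^H}$ groups of depth $H$. So every node has at most $\Delta=mN^{3^H}$ children, and the tree has size $N^{2^{O(h^2)}}$. Give the nodes \emph{types} $1,\dots,\Theta-1$ so that deeper nodes have larger types, and two nodes share a type exactly when they are tasks of one bag.

A node of depth $d$ and type $\tau$ receives an interval of length $(4\Delta)^{D-d}\Theta-\tau$. These lengths are positive and strictly decreasing in $\tau$. The root receives the whole path. Inside the interval of a node there is room for disjoint intervals of all its children, each flanked on both sides by an edge that belongs to no child. An edge has capacity $3^\tau$, where $\tau$ is the type of the deepest node whose interval contains it.

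Consider a bag of type $\tau$ whose thread starts at time $\pi$, and let $\tau'<\tau$ be the largest type of depth at most $\pi$. Create a job with the weight of the bag, the length of type $\tau$, and demand $3^\tau-3^{\tau'}\ge2\cdot3^{\tau-1}$. It fits only on edges of capacity at least $3^\tau$. Each maximal interval of such edges is the interval of a node of type at least $\tau$, and is long enough only if that type is $\tau$. So the possible placements of the job are exactly the intervals of the tasks in the bag.

Suppose that a task $u$ of this bag conflicts with a prefix $a$. The type of $a$ exceeds $\tau'$, so its demand is at least $2\cdot3^{\tau'}$. The two tasks overload the first edge of the interval of $u$, which has capacity $3^\tau$.

Conversely, in a selection the tasks using a given edge form a chain of prefixes $a_1,a_2,\dots$. By induction, $a_1,\dots,a_j$ have total demand at most $3^\tau$, where $\tau$ is the type of $a_j$. Indeed, $a_{j-1}$ does not conflict with $a_j$, so its type is at most the number $\tau'$ belonging to $a_j$. Hence no capacity is exceeded. \qed
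\end{proof}

\begin{lemma}\label{lem:yes}
If the formula is satisfiable, then some selection has weight at least $h/2$.
\end{lemma}
\begin{proof}
Fix a satisfying assignment. A letter drawn from $\mu$ is true with probability $1/3$. A gadget $\gamma$ is \emph{shadowed} if some gadget properly containing it has a thread that starts before $\gamma$ and whose selectors preceding $\gamma$ are all true. This depends only on the letters before $\gamma$. Select the task $(\gamma,i,\xi,g,\lambda)$ if $\gamma$ is not shadowed and all letters of $\lambda$ are true.

Every group has exactly one word of true letters, so each bag is used at most once. If a selected task conflicts with a prefix $a$, then its thread shadows the gadget of $a$, so $a$ is not selected. We therefore have a selection.

A gadget that is not shadowed is collected with probability $3^{-H}$. So the weight is the expected total share of such gadgets. For one thread, the expected number of later valleys of its gadget that are reached with all its selectors so far true is at most
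\[
\sum_{j=0}^{h-1}3^j3^{-k-j}+2m3^{-H}=\frac{h+2}{h^2}\le\frac2h .
\]
A gadget has $m$ threads and $2m$ valleys. Hence the threads of one rank shadow an expected share of at most $1/h$ of each lower rank. The weight is at least $\sum_{r=1}^h(1-(h-r)/h)\ge h/2$. \qed
\end{proof}

\begin{lemma}\label{lem:no}
If the formula is far, then every selection has weight at most $3+2/\delta$.
\end{lemma}
\begin{proof}
Fix a selection. We say that $\omega$ \emph{follows} a thread at time $s$ if the thread starts at time $s$ or earlier, and the first $s$ letters of $\omega$ are a prefix of a selected task of that thread. Once $\omega$ stops following a thread, it never follows it again. A gadget is \emph{free} if, at the time it begins, $\omega$ follows no thread of a gadget properly containing it.

We first bound the payment for gadgets that are not free. Suppose that $\omega$ collects $\gamma$, and follows a thread of a larger gadget when $\gamma$ begins. It cannot follow that thread when $\gamma$ ends, since two selected tasks would then conflict. Thus a thread accounts in this way for at most one collected gadget of each lower rank. There are $m/\sigma_r$ threads of rank $r$, and $\sum_{r'<r}\sigma_{r'}\le\sigma_r/(mT)$. So, for every $\omega$, this payment is at most
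\[
\sum_{r=1}^h\frac m{\sigma_r}\cdot\frac{\sigma_r3^H}{mT}=1 .
\]

Now fix a gadget $\gamma$ of rank $r$. Its thread $i$ \emph{holds} valley $j\ge i$ if $\omega$ follows the thread when that valley ends. Let $F_\gamma$ be the number of held valleys of $\gamma$ if $\gamma$ is free, and $0$ otherwise. Let $f_i(\xi)\in[0,1]$ be the probability, over a random group $g$, that the bag $(\gamma,i,\xi,g)$ is used. Here $\xi$ lists the letters of $\omega$ before the closing position of $\gamma$, except for the selectors of thread $i$. The expected payment for collecting $\gamma$ while it is free equals
\begin{equation}\label{eq:pay}
\frac{\sigma_r}m\sum_{i=1}^m\E\bigl[\mathbf 1_{\gamma\text{ free}}\,f_i(\xi)\bigr].
\end{equation}

Call thread $i$ \emph{fresh} if, when it starts, $\omega$ follows no earlier thread of $\gamma$. Both this event and the freeness of $\gamma$ are determined by $\xi$. If thread $i$ is not fresh, then valley $i-1$ is held. Threads that are not fresh therefore contribute at most $\E F_\gamma$ to the sum in~\eqref{eq:pay}.

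For the fresh threads, fix $i$ and $\xi$. Let $\Lambda\subseteq V^H$ consist of the words $\lambda$ for which some task $(\gamma,i,\xi,g,\lambda)$ is selected. Then $f_i(\xi)\le p(\Lambda)$. Let $0\le j<h$. If the letters on the first $k+j$ selectors of the thread form a prefix of a word of $\Lambda$, then the thread holds the $3^j$ valleys between selectors $k+j$ and $k+j+1$. The selectors are independent of $\xi$. So, given $\xi$, the expected number of valleys held by the thread is at least
\[
\E_{\alpha\sim\mu^k}\,\kappa(\Lambda_\alpha)\ \ge\ \delta h^2\,\E_{\alpha\sim\mu^k}\,p(\Lambda_\alpha)\ \ge\ \delta\,p(\Lambda)\ \ge\ \delta f_i(\xi).
\]
The first inequality is Lemma~\ref{lem:cost}. The second is a union bound over the $3^k=h^2$ prefixes of length $k$ in a random group. No valley is held by two fresh threads, because $\omega$ would be following the earlier one when the later one starts. Hence fresh threads contribute at most $\E F_\gamma/\delta$ to the sum in~\eqref{eq:pay}.

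We conclude that~\eqref{eq:pay} is at most $2(1+1/\delta)\,\E[F_\gamma]\,\sigma_r/(2m)$. Summing over all gadgets, the expected payment for free gadgets is at most $2(1+1/\delta)$ times the expected total share of the held valleys of free gadgets. A gadget inside a held valley is not free, so none of these valleys is nested in another. Their total share is thus at most $1$, and the lemma follows. \qed
\end{proof}

\begin{theorem}\label{thm:hard}
TW-UFP has no constant-factor approximation unless $\mathrm{P}=\mathrm{NP}$. Moreover, for some constant $\varepsilon>0$, it has no $\varepsilon\sqrt{\log\log n}$-approximation for large $n$, unless every problem in $\mathrm{NP}$ can be solved in quasi-polynomial time. Both statements hold even if every window is the whole path.
\end{theorem}
\begin{proof}
By Lemmas~\ref{lem:embed}, \ref{lem:yes} and~\ref{lem:no}, an approximation with ratio below $h/(6+4/\delta)$ distinguishes the two cases of Lemma~\ref{lem:pcp}. For constant $h$ the reduction takes polynomial time, which gives the first statement.

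For the second, let $h\ge3$ be the least power of three with $h^2\ge\log_2\log_2N$. The reduction then takes time $2^{(\log N)^{O(1)}}$. The number $n$ of jobs satisfies $\log\log n=O(h^2)$, so the gap is $\Omega(\sqrt{\log\log n})$. \qed
\end{proof}

\begin{corollary}
Unless $\mathrm{NP}$ has quasi-polynomial-time algorithms, the best ratio achievable in polynomial time is $\Theta(\sqrt{\log\log n})$, both for TW-UFP and for Bag-UFP.
\end{corollary}

\section{Final Remarks}\label{sec:final}

Letting each request choose its place turns UFP from a problem with an approximation scheme into one with no constant ratio, although the loss grows very slowly. The same balance appears in both bounds. The algorithm uses $t$ bands, each spanning a factor of $2^t$, and the hard instance uses $h$ ranks, each spanning a factor of $2^{O(h)}$.

The lower bound also applies to UFP without bags when the objective is monotone submodular, a problem studied by Adamaszek et al.~\cite{ACEW}. It suffices to drop the bag constraints from our instances and let the value of a set be the total weight of the bags it meets. We do not know whether $O(\sqrt{\log\log n})$ is achievable for every such objective.

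Other questions remain. We made no attempt to optimize the constants, and the best constant ratio for equal weights is unknown. Our hard instances have demands very close to the capacities, so they say nothing about the best ratio when the capacities may be slightly exceeded.

\appendix

\section{Omitted Proofs}\label{app:omitted}

\begin{proof}[of Lemma~\ref{lem:small}]
We use rounding with alteration, as in~\cite{CCKR}. Let $x$ be an optimal solution of the linear relaxation given by the capacity and bag constraints. A task has \emph{scale} $j$ if $2^j\le b_u<2^{j+1}$, in which case $d_u<2^{j-2}$.

The tasks of scale $j$ have fractional demand at most $2^{j+2}$ on any edge $e$. Indeed, those that use $e$ and are anchored weakly to its left all use the rightmost of their anchors, which has capacity less than $2^{j+1}$. The other side is symmetric.

Pick each task independently with probability $x_u/64$. For a task $u$ of scale $j$, let $Y_u$ be the number of other picked tasks in its bag. Let $Y'_u$ be $2^{2-j}$ times the demand of the other picked tasks of scale $j$ on the first edge of $P_u$. Keep a picked task if $Y_u+Y'_u<1$. This sum is independent of whether $u$ is picked, and its expectation is at most $1/64+1/4<1/2$. So the expected weight kept is at least $w\cdot x/128$.

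The bags are respected. Among the kept tasks of scale $j$ that use an edge $e$, take one that starts last. All the others use its first edge, so together they have demand at most $2^{j-1}$. Only scales with $2^j\le c_e$ use $e$, so the total demand on $e$ is at most $c_e$. \qed
\end{proof}

\begin{proof}[of Lemma~\ref{lem:pcp}]
For some $\eta_0>0$, it is NP-hard to distinguish satisfiable 3SAT instances from those in which every assignment violates an $\eta_0$ fraction of the disjunctions~\cite{Hastad}. We apply a local replacement in the style of Schaefer~\cite{Schaefer}. Each disjunction $l_1\vee l_2\vee l_3$ becomes nine clauses, with auxiliary variables of its own.

The clauses $\{f,a,b\}$, $\{f,b,c\}$ and $\{f,a,c\}$ force $f$ to be true and $a,b,c$ to be false. For the variable $v$ of each literal, the clause $\{v,\bar v,a\}$ forces a new variable $\bar v$ to be its negation. Finally, $\{\neg l_1,p,q\}$, $\{l_2,q,r\}$ and $\{\neg l_3,r,s\}$ can be satisfied together exactly when the disjunction holds. Satisfiability is preserved, and each violated disjunction forces a violated clause. So $\eta=\eta_0/9$ works. \qed
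\end{proof}

\section{Derandomizing}\label{app:derand}

Toss all the coins of \textsc{RoundStars} in advance, one for each block of each tree $T_i$ and one for each pair $(i,u)$. The event that a block is alive, or that a pair is picked, is then a conjunction of coins. Let $I_{i,u}$ indicate that $(i,u)$ is picked, let $Y_{i,u}$ be its number of witnesses, and put
\[
\Phi=\sum_{(i,u)}w_u\,I_{i,u}\,(1-Y_{i,u}).
\]
For every outcome, the returned packing has weight at least $\Phi$. The proof of Lemma~\ref{lem:round} shows that $\E\Phi\ge\theta\,w\cdot\bar x/12$.

Now $\Phi$ is a linear combination of polynomially many conjunctions of independent coins. So its expectation can be computed in polynomial time after any set of coins has been fixed. We fix the coins one at a time, each time choosing a value that does not decrease the conditional expectation. The resulting packing has weight at least $\E\Phi$.

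The same method applies to Lemma~\ref{lem:small}, with $\Phi=\sum_uw_uI_u(1-Y_u-Y'_u)$, where $I_u$ indicates that $u$ is picked. The algorithm of Theorem~\ref{thm:alg} is therefore deterministic.

\end{document}
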